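\documentclass{amsart}
\usepackage{amssymb,tikz}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}

\title[On Eremenko's conjecture in class $\B$]{On Eremenko's conjecture\\ for entire functions\\ with bounded singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an entire function with two singular values whose escaping set has a one-point component. Hence Eremenko's conjecture fails in the Eremenko--Lyubich class, and even in the Speiser class. We also prove the conjecture, with no assumption on the postsingular set, for Eremenko--Lyubich functions whose $n$-th iterated maximum modulus is at most an exponential tower of height $n+O(1)$. This growth condition is sharp.
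\end{abstract}

\maketitle

\section{Introduction}

The \emph{escaping set} of a transcendental entire function $f$ is
\[ I(f):=\{z\in\C: f^n(z)\to\infty\}. \]
We are concerned with two properties, the second of which implies the first.
\begin{enumerate}
\item[(E)] $I(f)$ has no bounded component.
\item[(UE)] Each point of $I(f)$ lies in an unbounded connected set on which the iterates of $f$ tend to $\infty$ uniformly.
\end{enumerate}
Eremenko \cite{E} conjectured that (E) always holds. Let $\B$ be the \emph{Eremenko--Lyubich class} of those $f$ for which the set $\sing(f^{-1})$ of critical and asymptotic values is bounded. Rempe \cite{R1} proved (E) for every $f\in\B$ whose postsingular set
\[ \mathcal P(f):=\overline{\bigcup_{j\ge0}f^j(\sing(f^{-1}))} \]
is bounded. Rottenfu{\ss}er, R\"uckert, Rempe and Schleicher \cite{RRRS} proved (UE) for functions of finite order in $\B$ and for their finite compositions.

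Mart\'i-Pete, Rempe and Waterman \cite{MRW} have disproved the conjecture, but their examples lie outside $\B$. They ask whether a counterexample exists in $\B$; see also \cite[Section 1]{R2}. In other words, is the hypothesis on $\mathcal P(f)$ in Rempe's theorem needed? We show that one unbounded singular orbit is enough to destroy the conclusion.

\begin{thm}[A counterexample with two singular values]\label{thm:counter}
There is a transcendental entire function $f$ with exactly two singular values such that some component of $I(f)$ is a single point. One singular orbit converges to an attracting fixed point, and the other tends to $\infty$.
\end{thm}

\begin{remark}
The number two is optimal. A function with only one singular value is conjugate to an exponential map, and these satisfy (E) by \cite{SZ}.
\end{remark}

On the other hand, the hypothesis on $\mathcal P(f)$ can be dropped for a range of growth that extends far beyond finite order. Let $M(r,f)$ denote the maximum modulus. We call a nondecreasing function $\Phi$ \emph{tower-bounded} if for every $r$ there is $k$ such that the iterates of $\Phi$ satisfy
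\[ \Phi^n(r)\le\exp^{n+k}(1)\qquad\text{for all }n\ge0. \]

\begin{thm}[Escaping components of tower-bounded maps]\label{thm:positive}
If $f\in\B$ and $M(\cdot,f)$ is tower-bounded, then $f$ satisfies {\rm(UE)}, and hence {\rm(E)}.
\end{thm}

\begin{remark}
The hypothesis holds if $\log^{j+1}M(r,f)=O(\log^j r)$ for some $j\ge1$, where $\log^j$ is the iterated logarithm. The case $j=1$ is that of finite order. The case $j=2$ already includes the functions from \cite{RRRS,Br} whose escaping sets contain no curve to $\infty$.
\end{remark}

\begin{thm}[Sharpness of the growth condition]\label{thm:sharp}
Let $p:[e,\infty)\to[1,\infty)$ be nondecreasing, and suppose that
\begin{equation}\label{eq:Phi}
\Phi(r):=\exp\exp\bigl((\log r)^{p(r)}\bigr)
\end{equation}
is not tower-bounded. Then there is a function $f$ as in Theorem \ref{thm:counter} with $M(r,f)\le\Phi(r)$ for all large $r$.
\end{thm}

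So a growth bound of the form \eqref{eq:Phi} implies (E) in class $\B$ \emph{if and only if} it is tower-bounded, and the same is true of (UE). Theorem \ref{thm:counter} is the case $p(r)=r$ of Theorem \ref{thm:sharp}. We do not address the other part of the question in \cite{MRW}, which concerns functions of finite order outside $\B$.

The idea of the counterexample is as follows. We let hook-shaped pieces of tracts bend around the points of the orbit of a critical value $v$. Pulling back such a hook along this orbit gives a thin finger, which starts far out, turns around $v$ and then leaves towards $\infty$. One more pullback, past a critical point, straightens the finger. Repeating this process yields a set that has an escaping point at one end, and is cut by non-escaping points arbitrarily close to this end.

Several ingredients come from earlier work. Orbits that run through ever longer initial parts of a sequence of strips, and are isolated by curves in an attracting basin, are used in \cite{MRW}. Shadowing by interval maps is used in \cite{R2}, where (UE) was shown to fail for some hyperbolic maps; these maps still satisfy (E), by \cite{R1}. Our entire function is built by a variant of Bishop's quasiconformal folding \cite{Bi}, which we carry out directly because we need control near specific critical points. The proof of Theorem \ref{thm:positive} combines the exponential separation of orbits from \cite{RRRS} with the familiar method of pulling back horizontal rays; compare \cite[Proposition 2.6]{BR}.

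\subsection*{Background and Notation}
See \cite{BR} for background on escaping sets and \cite{AIM} for quasiconformal maps. We write $\mathbb H_R:=\{\re z>R\}$, $x_+:=\max(x,0)$ and $\lg:=\log_{16}$. The notation $a\asymp b$ means that $a/b$ lies between two positive constants.

\section{Preliminaries}

Let $f\in\B$, and let $R>0$ be so large that $f(0)$ and the closure of $\sing(f^{-1})$ lie in $\{|z|<e^R\}$. Then $f$ has a \emph{logarithmic transform}
\[ F:\{\zeta:|f(e^\zeta)|>e^R\}\to\mathbb H_R,\qquad \exp\circ F=f\circ\exp. \]
It maps each component of its domain (each \emph{tract}) conformally onto $\mathbb H_R$. By \cite[Lemma 1]{EL}, every inverse branch satisfies
\begin{equation}\label{eq:EL}
|(F^{-1})'(w)|\le\frac{4\pi}{\re w-R}.
\end{equation}

We also use the following facts.
\begin{enumerate}
\item[(P1)] For $C\ge1$, the function $x\mapsto e^{Cx}$ is tower-bounded. Indeed, for large $x$ we have $2Ce^{Cx}\le\exp(2Cx)$, so its $n$-th iterate is at most $\exp^n(2Cx)$. In the variable $x=\log^j r$, this justifies the remark after Theorem \ref{thm:positive}.
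\item[(P2)] If $h$ is entire and $\beta$ is a continuous branch of $h^{-1}$ on a domain $D$, then $\beta$ is holomorphic and $\beta(D)$ is a component of $h^{-1}(D)$. Indeed, $\beta(D)$ is open, and it equals the relatively closed set $\{z\in h^{-1}(D):\beta(h(z))=z\}$.
\item[(P3)] If $h$ is entire and nonconstant and $A$ is closed, connected and unbounded, then all components of $h^{-1}(A)$ are unbounded. Otherwise $h^{-1}(A)$ has a nonempty compact relatively open subset, and its image would be such a subset of $A$.
\item[(P4)] A quasiconformal map $\varphi:\C\to\C$ fixing $0$ is quasisymmetric. In particular, $|z|\asymp|w|$ implies $|\varphi(z)|\asymp|\varphi(w)|$, and $\log|\varphi(z)|\asymp\log|z|$ as $z\to\infty$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:positive}}

Set $\nu(t):=\log M(e^t,f)$, and take $R$ and $F$ as above, with $\nu(t)\ge t$ for $t\ge R$. Let $w,w'\in\mathbb H_{R+1}$ and $d:=|w-w'|$. Integrating \eqref{eq:EL} along the polygonal path through $w$, $w+d$, $w'+d$, $w'$ gives, for every inverse branch,
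\begin{equation}\label{eq:sep}
|F^{-1}(w)-F^{-1}(w')|\le\vartheta(d):=4\pi+8\pi\log(1+d).
\end{equation}
By hypothesis, for each $t\ge R+1$ there is $A(t)\ge21$ with $\nu^n(t)\le\exp^n(A(t))$ for all $n$. Since $\vartheta(30e^x)\le30x$ for $x\ge21$, we obtain
\begin{equation}\label{eq:balance}
\vartheta^n(\nu^n(t))\le30A(t)\qquad(n\ge0).
\end{equation}

Let $z_0\in I(f)$. We shall find a \emph{closed} set through $z_0$ as in (UE). By (P3), we may replace $z_0$ by an iterate. So assume that $z_0=e^{\zeta_0}$, where all $\zeta_n:=F^n(\zeta_0)$ are defined and satisfy $\re\zeta_n>R+1+30A(R+1)$.

For $N\ge0$, let $\gamma_{N,N}:=\zeta_N+[0,\infty)$. For $n<N$, let $\gamma_{n,N}$ be the image of $\gamma_{n+1,N}$ under the branch of $F^{-1}$ that takes $\zeta_{n+1}$ to $\zeta_n$. We claim that $\gamma_{n,N}\subset\mathbb H_{R+1}$, so that the recursion can continue, and that for $t\ge R+1$,
\begin{equation}\label{eq:close}
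w\in\gamma_{n,N},\ \re w\le t\quad\Longrightarrow\quad|w-\zeta_n|\le30A(t).
\end{equation}
We use descending induction on $n$. For such $w$ we have $\re F^{N-n}(w)\le\nu^{N-n}(t)$. As $F^{N-n}(w)$ lies on the horizontal ray $\gamma_{N,N}$, it follows that $|F^{N-n}(w)-\zeta_N|\le\nu^{N-n}(t)$. Applying \eqref{eq:sep} $N-n$ times and then \eqref{eq:balance} proves \eqref{eq:close}. The case $t=R+1$ shows that $\gamma_{n,N}\subset\mathbb H_{R+1}$.

By \eqref{eq:close}, $\gamma_{n,N}\subset\mathbb H_t$ for all $N\ge n$ as soon as $\re\zeta_n>t+30A(t)$. Hence $f^n\to\infty$ uniformly on $X\cap\C$, where $X$ is a Hausdorff limit of a subsequence of the continua $\exp(\gamma_{0,N})\cup\{\infty\}$. Now $X$ is a continuum containing $z_0$ and $\infty$. By the boundary bumping theorem \cite[Chapter V]{N}, the component of $X\cap\C$ containing $z_0$ is unbounded. This is the required set. \qed

\section{Construction of a model function}

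From now on, $\Phi$ is as in Theorem \ref{thm:sharp}. By (P1), $p(r)\to\infty$. Put $\mu(t):=\log\log\Phi(e^t)=t^{p(e^t)}$. Let $R_1\ge8$ be a power of two, and let $R_{n+1}$ be the least power of two with $R_{n+1}\ge\mu(e^{R_n})$. Then $\exp^2(R_{n+1})\ge\Phi^n(\exp^2(R_1))$. So, if $R_1$ is large enough,
\begin{gather}
R_{n+1}\ge16^{62R_n}\quad\text{for all }n,\label{eq:R}\\
\text{there is no $k$ such that $R_n\le\exp^{n+k}(1)$ for all $n$.}\label{eq:fast}
\end{gather}
The construction depends on a sequence of real numbers $r_n\in[1,R_n]$, which will be chosen in the next section.

\subsection*{The staircase}
Set $\varrho_1:=0$ and $\varrho_{n+1}:=16^{R_n}$, and define
\[ B_0:=[0,\infty)\times[-1,0],\qquad B_n:=[\varrho_n,\infty)\times[12(n-1),12n],\qquad S:=\bigcup_{n\ge0}B_n. \]
We denote the real part by $x$. On $B_n$, $n\geq 1$, we also use $\xi_n:=x-\varrho_n$.

The shear $(x',y'):=(x+y+1,y+1)$ takes $S$ to a region $\{x'\ge0,\ 0\le y'\le Y(x')\}$, where $Y$ is piecewise linear with slopes $0$ and $1$. We have $Y(t)=\min(t,13)$ on $[0,\varrho_2]$, and $12n-11\le Y\le12n+1$ on $[\varrho_n,\varrho_{n+1}]$ for $n\ge2$. Define
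\[ T(x):=\int_1^x\frac{dt}{Y(t)},\qquad \Theta:=\exp\Bigl(T(x')+\frac{\pi iy'}{Y(x')}\Bigr),\qquad\Lambda(x):=\lg(1+T(1+x)). \]
The derivative of $\log\Theta$ with respect to $(x',y')$ is a multiple of $\left(\begin{smallmatrix}1&0\\ -\pi y'Y'/Y&\pi\end{smallmatrix}\right)$. So $\Theta$ is a quasiconformal homeomorphism of $S$ onto the closed upper half-plane, which takes the bottom side of $B_0$ to $[0,\infty)$. Moreover, $\log|\Theta|=T(x)+O(1)$ as $x\to\infty$.

Since $Y(t)=O(\log t)$, we have $T(x)/\sqrt x\to\infty$. Also $1\le Y(t)\le13\sqrt t$ for $t\ge1$. Hence $\Lambda$ is increasing and $\frac12$-Lipschitz on $[0,\infty)$, and
\begin{equation}\label{eq:Lambda}
0\le\Lambda(x)\le\lg(1+x),\qquad x\le16^{2\Lambda(x)+2}.
\end{equation}

\subsection*{Cells, levels and chains}
Let $n\ge1$ and $R_n=2^q$. A \emph{band} is a stack of horizontal rows with heights
\[ 2^{-1},2^{-2},\dots,2^{-q},\ \underbrace{2^{-q},\dots,2^{-q}}_{2^q+2},\ 2^{-q},\dots,2^{-2},2^{-1}. \]
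It has total height $3$ and between $R_n$ and $2R_n$ rows. We divide $B_n$, from the bottom up, into a band, the \emph{lower row}, a band, the \emph{middle row}, a band and the \emph{upper row}. The three named rows have height $1$. Each row is cut into closed squares, called \emph{cells}. We number the rows of $\bigcup_{n\ge1}B_n$ by $k=1,2,\dots$ from the bottom; then $k\le14R_n$ in $B_n$.

To each row $k$ of $B_n$ assign an integer $d_k\in[0,r_n]$, with $|d_{k+1}-d_k|\le1$, such that $d_k=\lfloor r_n\rfloor$ for the lower row, while $d_k=0$ for the first row and from the middle row upwards. This is possible since $r_n\le R_n$. For a cell $Q$ in this row, put $m(Q):=\lfloor\min_Q\xi_n\rfloor$. The \emph{level} of $Q$ is
\[ \ell(Q):=2k+\varrho_n+|m(Q)-d_k|\ \ge2. \]
Cells that share a segment are \emph{neighbors}; their levels differ by at most $3$. The \emph{successor} of $Q$ is
\begin{itemize}
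\item its right neighbor, if $Q$ is in the upper row, or in the middle row with $m(Q)\ge2$, or in the lower row with $m(Q)\ge\lfloor r_n\rfloor$;
\item its left neighbor, if $Q$ is in the lower row with $1\le m(Q)<\lfloor r_n\rfloor$;
\item its leftmost upper neighbor in all other cases.
\end{itemize}
The successor always has a larger level than $Q$. The \emph{chain} of $Q$ consists of $Q$ and its iterated successors.

Let $\alpha_n,\beta_n,\gamma_n$ be the values of $2k+\varrho_n$ for the lower, middle and upper row of $B_n$. They do not depend on the sequence $(r_n)$, and
\begin{equation}\label{eq:abc}
2R_n\le\alpha_n,\qquad\alpha_n+2R_n\le\beta_n\le\gamma_n\le29R_n.
\end{equation}
Three chains in $B_n$ will matter; see Figure \ref{fig}. Let $Q_n$ be the cell of the middle row with $m=2$. Let $Q_n^+$ and $Q_n^-$ be the cells of the lower row with $m=\lfloor r_n\rfloor$ and $m=\lfloor r_n\rfloor-1$. The chains of $Q_n$ and $Q_n^+$ run straight to the right, with levels $\beta_n+m$ and $\alpha_n+m-\lfloor r_n\rfloor$, respectively.

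The chain of $Q_n^-$ runs to the left with levels $\alpha_n+\lfloor r_n\rfloor-m$, climbs the left side of $B_n$, and follows the upper row with levels $\gamma_n+m$. It lies in the \emph{hook} $\Gamma_n$, which is the union of the upper row, the part $\{\xi_n\le\lfloor r_n\rfloor\}$ of the lower row, and the part $\{\xi_n\le1\}$ of the rows between them. Note that $\Gamma_n$ is simply connected and disjoint from $Q_n$.

\begin{figure}[ht]
\begin{tikzpicture}[scale=.75]
\draw[gray] (11,-.7)--(0,-.7)--(0,2.4)--(11,2.4);
\draw[thick,->] (6,0)--(.4,0)--(.4,2)--(10.6,2);
\draw[thick,->] (1.8,1)--(10.6,1);
\draw[thick,->] (6.6,0)--(10.6,0);
\draw (6.3,-.25)--(6.3,.25);
\fill (6,0) circle(2pt) node[above left]{$Q_n^-$};
\fill (6.6,0) circle(2pt) node[above right]{$Q_n^+$};
\fill (1.8,1) circle(2pt) node[left]{$Q_n$};
\end{tikzpicture}
\caption{The three distinguished chains in $B_n$.}\label{fig}
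\end{figure}

In the next proposition, and afterwards, we use the map $\varphi$ to regard subsets of $S$ as subsets of the closed upper half-plane. The functions $x$ and $\xi_n$ are transferred in the same way. We say that a point $z$ \emph{follows} a cell $Q$ if $z$ lies in a cell $Q'$ of the chain of $Q$ with
\begin{equation}\label{eq:follow}
\bigl|\ell(Q')-\max\bigl\{\ell(Q),\ \lg\log(3+|g(z)|)\bigr\}\bigr|\le3.
\end{equation}

\begin{prop}[The model function]\label{prop:model}
There are a real transcendental entire function $g$ with $\sing(g^{-1})=\{0,1\}$ and a quasiconformal map $\varphi_0:\C\to\C$, which fixes $0$ and $1$ and commutes with complex conjugation, such that the following hold for $\varphi:=\varphi_0\circ\Theta$.
\begin{enumerate}
\item[(i)] $|g|\le1$ on $B_0$, and $\log|g|\le2\pi\cdot16^{\ell(Q)+1}$ on each cell $Q$.
\item[(ii)] There is a univalent map $\iota$ on the left half-plane with $g\circ\iota=\exp$ that maps some ray $(-\infty,-t_0]$ onto $[0,\infty)$.
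\item[(iii)] For each cell $Q$ there is a holomorphic map $\chi_Q$ on $\{|\im u|<2\pi\}$ with $g\circ\chi_Q=\exp$ whose values follow $Q$. If $\re u\le16^{\ell(Q)}$, then $\chi_Q(u)\in Q$.
\item[(iv)] For each $n$ there is a domain $\Omega_n$ such that $g:\Omega_n\to\C\setminus(-\infty,0]$ is a double covering, branched only over $1$. Every point of $\Omega_n$ follows $Q_n^+$ or $Q_n^-$. Of the two inverse branches over $\C\setminus(-\infty,1]$, one has values following $Q_n^+$ and the other has values following $Q_n^-$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: folding a cell.} An \emph{edge} of a cell is its intersection with a neighbor, or a side along which it has no neighbor. A cell has at most six edges. The edge between $Q$ and its successor is the \emph{exit} of $Q$ and an \emph{entry} of the successor; its \emph{weight} is $L(Q):=16^{\ell(Q)+1}$. All other edges are \emph{walls}. The weight of a wall is $16^{\ell'}$, where $\ell'$ is the least level of a cell containing it.

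Fix $Q$, and write $\ell=\ell(Q)$. Let $e_1,\dots,e_h$ be the edges other than the exit, in positive order starting after the exit. Their weights belong to $\{16^{\ell-3},\dots,16^{\ell}\}$, and $h\le5$. Divide the base of the square $[0,L(Q)]^2$ into consecutive intervals
\[ J_0,\ I_1,\ J_1,\ \dots,\ I_h,\ J_h, \]
where $|I_i|$ is the weight of $e_i$ and $|J_i|=16^\ell$ for $i<h$. Then $|J_h|\ge16^\ell$, and all endpoints are even integers. We call the $J_i$ \emph{gaps}. For each entry $e_i$, remove the square with base $I_i$ from $[0,L(Q)]^2$. The closure of what remains is a polygon $\Pi(Q)$.

Now slit $Q$ from each endpoint of each of its edges halfway to its center. Let $\eta_Q$ be an orientation-preserving piecewise linear homeomorphism from the slit cell onto $\Pi(Q)$ that maps, with constant speed,
\begin{itemize}
\item the two sides of each slit to the two halves of the corresponding gap;
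\item each wall $e_i$ to $I_i$;
\item each entry $e_i$ to the three sides of the removed square other than $I_i$;
\item the exit to the three sides of $[0,L(Q)]^2$ other than the base.
\end{itemize}
Such a map exists because a piecewise linear homeomorphism between the boundaries of two polygonal disks extends piecewise linearly to the disks. Up to similarities, only finitely many configurations occur. We choose one map for each, so that the $\eta_Q$ are uniformly quasiconformal.

On the exit of a cell, its map and that of its successor differ by an integer translation. Consider a maximal family of cells that is connected through exits. After integer translations, the maps $\eta_Q$ of this family fit together. As levels are positive, each cell $Q$ belongs to only finitely many chains. So, by induction on the level, the polygons of $Q$ and its iterated predecessors tile a square of side $L(Q)$. Along a chain these squares exhaust the closed upper half-plane, because of the gaps $J_0$ and $J_h$.

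Thus the union of the family, cut along walls and slits, is mapped homeomorphically onto the closed upper half-plane. We call it a \emph{channel}, and denote this coordinate on it by $w$.

\emph{Step 2: a quasiregular map.} Choose an orientation-preserving bi-Lipschitz homeomorphism $\psi$ from $\{|z|\ge1,\ \im z\ge0\}$ onto the closed upper half-plane that is the identity on $[1,\infty)$ and for $|z|\ge2$, and satisfies $\psi(-1)=0$. Extend it to $\{|z|\ge1\}$ by reflection, and set
\[ E(w):=\psi(e^{-2\pi iw})\qquad(\im w\ge0). \]
Then $E$ has period $1$. On $\R$ it is even and takes values in $[0,1]$, with $E=1$ on $\Z$. Define $g_0:=E\circ\eta_Q$ on each cell $Q$. Periodicity makes $g_0$ continuous across exits. Periodicity and evenness make it continuous across walls and slits.

We modify this definition along the bottom of $B_1$. In the vertical half-strips over the intervals $I_i$ that correspond to walls on this side, we replace $E(w)$ by $e^{-2\pi iw}$. The two functions agree when $\re w\in\Z$ or $\im w\ge1$, so $g_0$ remains continuous. On the bottom of $B_1$ we now have $g_0(x)=e^{-2\pi iV(x)}$, where $V(0)=0$ and $V'(x)=2\cdot16^{2+\lfloor x\rfloor}$.

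The function $\sinh(\pi\zeta/2)$ maps $B_0$ onto the closed fourth quadrant. Compose it with the radial stretch that changes the modulus $\sinh(\pi x/2)$ into $V(x)$. This stretch is quasiconformal, because $V'/V\asymp\coth(\pi x/2)$. The composition $\eta_0$ extends $V$, and we put $g_0:=e^{-2\pi i\eta_0}$ on $B_0$.

Now $g_0$ is continuous on $S$, quasiregular in the interior and real on $\partial S$. Hence $g_0\circ\Theta^{-1}$ extends by reflection to a quasiregular map of $\C$. By the measurable Riemann mapping theorem, this extension equals $g\circ\varphi_0$, where $g$ is real entire and $\varphi_0$ is normalized as in the statement. Property (i) is immediate. For (ii), put $\iota(u):=\varphi(\eta_0^{-1}(iu/2\pi))$ on the third quadrant and reflect. In particular, $g$ is transcendental and $0$ is an asymptotic value.

\emph{Step 3: singular values.} Cut each channel into the half-strips $\{j<2\re w<j+1\}$, $j\in\Z$. Where $E$ was modified, join the half-strip to the corresponding half-strip in the quadrant $\eta_0(B_0)$. We call the resulting domains, and their mirror images, \emph{sheets}. Their closures cover $\C$.

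Each sheet is mapped by $g$ homeomorphically onto the upper or lower half-plane, and the inverse extends continuously to $\R\setminus\{0\}$. Let $J$ be one of the intervals $(-\infty,0)$, $(0,1)$ and $(1,\infty)$. Along its boundary arc over $J$, a sheet meets exactly one other sheet. Since $g$ is open, the latter lies over the opposite half-plane. So every component of $g^{-1}((\C\setminus\R)\cup J)$ is mapped homeomorphically onto $(\C\setminus\R)\cup J$. Hence $\sing(g^{-1})\subset\{0,1\}$.

\emph{Step 4: inverse branches.} Let $Q=Q^0,Q^1,\dots$ be a chain, and let $w$ lie vertically above a gap or a wall interval of $\Pi(Q)$. The corresponding point $z$ lies in $Q$ if $\im w\le L(Q)$, and in $Q^i$ if $L(Q^{i-1})\le\im w\le L(Q^i)$. Also $\log|g(z)|=2\pi\im w$, unless both sides are at most $\log2$. It follows that $z$ follows $Q$.

Let $a\in\Z$ be the midpoint of a gap of $\Pi(Q)$, and consider the four sheets in $\{|\re w-a|<1\}$. The inner two meet along a vertical ray over $[1,\infty)$, and along the slit over $(0,1]$. Each outer sheet meets an inner one over $(-\infty,0)$. So the four inverse branches of $g$, composed with $\exp$, fit together to give the map $\chi_Q$ in (iii).

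Finally, the edge between $Q_n^+$ and $Q_n^-$ is a wall. Take a point in its interior at which $w$ is an integer. Exactly four sheets meet there, two on each side of the wall. Together with their boundary arcs over $(0,\infty)$, they form the domain $\Omega_n$. The points of $\Omega_n$ over $(0,1]$ are those on the wall, and the two sides of the wall give the two branches in (iv). In particular, $1$ is a critical value.
\end{proof}

Note that $B_n\cap[0,\infty)=\emptyset$ for $n\ge1$. By (P4),
\begin{equation}\label{eq:modulus}
\log|z|\asymp T(x(z))\qquad\text{as $z\to\infty$, $\im z\ge0$.}
\end{equation}

\begin{lem}[Growth]\label{lem:growth}
If $f=b+cg$ with $b,c\in\C$, then $M(r,f)\le\Phi(r)$ for large $r$.
\end{lem}
\begin{proof}
Let $z$ be large, with $\im z\ge0$ and $\varrho_n\le x=x(z)<\varrho_{n+1}$. Any cell containing $z$ has level at most $29R_n+x$. By (i), both $|f(z)|$ and $|f(\bar z)|$ are at most $\exp^2(O(R_n+x))$. Since $p\to\infty$, we have $x=o(\mu(\sqrt x))$. Since $\mu(t)/t$ is nondecreasing and $4^{R_{n-1}}=\sqrt{\varrho_n}$, also
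\[ R_n\le2\mu(e^{R_{n-1}})\le2(e/4)^{R_{n-1}}\mu(\sqrt x)=o(\mu(\sqrt x)). \]
Finally, $\sqrt x\le\log|z|$ by \eqref{eq:modulus}.
\end{proof}

\section{Proof of Theorems \ref{thm:counter} and \ref{thm:sharp}}

\subsection*{Choice of the hooks}
We first define the interval maps that our inverse branches will shadow. For $\xi\ge0$, set $\lambda_n(\xi):=\Lambda(\varrho_{n+1}+\xi)$ and
\begin{align*}
a_n(\xi)&:=(\lambda_n(\xi)-\beta_n)_+,\qquad\qquad c_n(\xi):=(\Lambda(\xi)-\alpha_n)_+,\\
\kappa_n(\xi)&:=-r_n+\min\{r_n,(\lambda_n(\xi)-\alpha_n)_+\}+(\lambda_n(\xi)-\gamma_n)_+.
\end{align*}
These maps are nondecreasing, unbounded and, by \eqref{eq:abc}, $\frac12$-Lipschitz. Since $\lambda_n(1)\le R_n+1<\alpha_n$, we have $a_n(0)=c_n(0)=0$, and $\kappa_n=-r_n$ on $[0,1]$. Only $\kappa_n$ depends on the sequence $(r_n)$. Put $A_N:=a_1\circ\dots\circ a_{N-1}$.

The next lemma is the only place where \eqref{eq:fast} is used.

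\begin{lem}[Long hooks are available]\label{lem:long}
The sequence $A_N(R_N)$ is unbounded.
\end{lem}
\begin{proof}
Otherwise, take $x_1>\sup_NA_N(R_N)$ and choose $x_{n+1}$ with $a_n(x_{n+1})=x_n$. Then $A_n(x_n)=x_1$, so $x_n>R_n$ for all $n$. Hence $\Lambda(x_{n+1})\le\beta_n+x_n\le30x_n$, and $x_{n+1}\le16^{62x_n}$ by \eqref{eq:Lambda}. By (P1), this contradicts \eqref{eq:fast}.
\end{proof}

We now choose integers $1=N_1<N_2<\dots$ together with the $r_n$. When $j$ is given, we abbreviate $N:=N_j$ and $N':=N_{j+1}$. We also set
\[ e_j:=-r_N,\qquad u_j(s):=\sgn(s)\,c_{N+1}(A_{N'}(|s|)),\qquad h_j(s):=\kappa_N(r_{N+1}+u_j(s)). \]

\begin{lem}[Choice of parameters]\label{lem:param}
The sequences $(N_j)$ and $(r_n)$ can be chosen with the following properties.
\begin{enumerate}
\item[(a)] $u_j(r_{N'})=r_{N+1}$ for all $j$. Thus $h_j:[e_{j+1},\infty)\to[e_j,\infty)$ is well defined, nondecreasing and $\frac12$-Lipschitz, and $h_j(e_{j+1})=e_j$.
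\item[(b)] For every $i\ge1$ there is a sequence $(t^i_j)_{j\ge i}$ with $t^i_i=e_i+1$ and $h_j(t^i_{j+1})=t^i_j$, such that $t^i_j=0$ for infinitely many $j$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a sequence $i(j)\in\{1,\dots,j\}$ that takes every positive integer value infinitely often. Start with $r_1:=1$ and $t_1^1:=0$. Suppose that $N=N_j$, the numbers $r_1,\dots,r_N$ and points $t^i_j\in(e_j,R_N]$, $i\le j$, have been defined.

Choose $y_i$ with $\kappa_N(y_i)=t^i_j$. Then $y_i>1$ and $\lambda_N(y_i)\le\gamma_N+R_N\le30R_N$. By \eqref{eq:Lambda} and \eqref{eq:R}, $y_i\le R_{N+1}$. So we may set $r_{N+1}:=y_{i(j)}$.

By Lemma \ref{lem:long}, we can choose $N'\ge N+2$ such that $u_j(R_{N'})\ge\max_iy_i$. Take $r_{N'}\le R_{N'}$ with $u_j(r_{N'})=r_{N+1}$; then $r_{N'}\ge r_{N+1}\ge1$. Put $r_n:=1$ for $N+1<n<N'$.

The continuous function $r_{N+1}+u_j$ vanishes at $e_{j+1}$. So it takes the value $y_i$ at some point $t^i_{j+1}\in(e_{j+1},R_{N'}]$, and for $i=i(j)$ we take $t^i_{j+1}=0$. Setting $t^{j+1}_{j+1}:=e_{j+1}+1$ completes the inductive step.
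\end{proof}

\subsection*{Choice of the singular values}
Fix these parameters, and let $g$ be given by Proposition \ref{prop:model}. For $b>0$ and $v\in Q_1$, consider
\[ f:=b+(v-b)g,\qquad D:=\C\setminus[b,\infty),\qquad U(z):=\log(z-b)-\log(v-b), \]
where $z\in D$ and arguments are taken in $(0,2\pi)$. The singular values of $f$ are $b$ and $v$. Since $\im v>0$, we have $|\im U|<2\pi$ on $D$, and $|\im U|<\pi$ on $\bigcup_{n\ge1}B_n\subset D$. So
\[ \sigma_n:=\chi_{Q_n}\circ U:D\to B_n\qquad\text{and}\qquad\tau_n:=\chi_{Q_n^-}\circ U:D\to\Gamma_n \]
are branches of $f^{-1}$. They depend continuously on $v$.

\begin{lem}[Singular orbits]\label{lem:orbits}
There are $b>0$ and points $v_n\in Q_n$ such that, for $v=v_1$, the ray $[b,\infty)$ lies in the basin of an attracting fixed point of $f$, and $\sigma_n(v_{n+1})=v_n$ for all $n$. In particular, $I(f)\subset D$ and $v\in I(f)$.
\end{lem}
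\begin{proof}
Let $b:=\iota(-t)$ with $t$ large; note that $b\to\infty$ as $t\to\infty$. Koebe's distortion theorem gives $b=O(t^2)$ and $|\iota'(-t)|\ge8ct^{-3}$ for some $c>0$. By the one-quarter theorem, $\iota(\{|u+t|<t/2\})$ contains the disk $\Delta$ of radius $ct^{-2}$ around $b$. Hence $|f-b|=O(t^2e^{-t/2})$ on $\Delta\cup[b,\infty)$, uniformly in $v\in Q_1$. For large $t$, this set is therefore mapped into a compact subset of $\Delta$, which proves the first claim.

For $v\in Q_1$ and $z\in Q_{n+1}$ we have
\[ \re U(z)\le\log\Bigl(1+\frac{|z-v|}{|v-b|}\Bigr). \]
By \eqref{eq:modulus}, the right-hand side is $O(16^{R_n})$, uniformly for large $b$. Since $\ell(Q_n)\ge2R_n$, it is at most $16^{\ell(Q_n)}$ for $n\ge n_0$, where $n_0$ is independent of $b$. By increasing $b$, we obtain the same bound for $n<n_0$.

Now (iii) shows that $\sigma_n(Q_{n+1})\subset Q_n$ for all $n$ and all $v\in Q_1$. So $(v_n)_n\mapsto(\sigma_n(v_{n+1}))_n$, with the $\sigma_n$ formed for $v=v_1$, is a continuous self-map of $\prod_nQ_n$. This space is homeomorphic to the Hilbert cube, and hence the map has a fixed point by Schauder's theorem.
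\end{proof}

We fix this function $f$. In view of Lemma \ref{lem:growth}, it only remains to find a one-point component of $I(f)$.

\subsection*{Straightening the hooks}
From now on, the terms $O(1)$ may depend on $f$, but not on points or indices. By \eqref{eq:modulus},
\begin{equation}\label{eq:size}
\lg\log(3+|e^{U(z)}|)=\Lambda(x(z))+O(1)\qquad\text{on }\bigcup_{n\ge1}B_n.
\end{equation}
Define a continuous signed coordinate $s_n:\Gamma_n\to[-r_n,\infty)$ by $s_n:=(\xi_n-1)_+$ in the upper row and $s_n:=-(\xi_n-1)_+$ elsewhere. Combining \eqref{eq:follow} and \eqref{eq:size} with the levels along the chains of $Q_n$ and $Q_n^-$, we obtain for $z\in B_{n+1}$ that
\begin{equation}\label{eq:step}
\xi_n(\sigma_n(z))=a_n(\xi_{n+1}(z))+O(1),\qquad s_n(\tau_n(z))=\kappa_n(\xi_{n+1}(z))+O(1).
\end{equation}
Under composition, the errors are bounded by a geometric series. So for $n\le k$ and $z\in B_k$,
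\begin{equation}\label{eq:route}
\xi_n(\sigma_n\circ\dots\circ\sigma_{k-1}(z))=a_n\circ\dots\circ a_{k-1}(\xi_k(z))+O(1).
\end{equation}
We write $\Psi_k:=\sigma_1\circ\dots\circ\sigma_{k-1}$. This map is univalent on $D$, and $\Psi_k(v_k)=v$.

According to \eqref{eq:route}, these pullbacks treat the two legs of a hook alike. The key step is that the next pullback sends them in opposite directions.

\begin{prop}[Straightening]\label{prop:straight}
For each $j$ there is a continuous map $\omega_j:\Gamma_{N'}\to B_{N+1}$ such that $f\circ\omega_j=\Psi_{N'}$ and
\[ \xi_{N+1}(\omega_j(z))=r_{N+1}+u_j(s_{N'}(z))+O(1). \]
\end{prop}
\begin{proof}
The map $W:=\exp\circ\,U\circ\Psi_{N'}:B_{N'}\to\C\setminus(-\infty,0]$ is continuous and injective. It takes the value $1$ at $v_{N'}\notin\Gamma_{N'}$. As $\Gamma_{N'}$ is simply connected, $W|_{\Gamma_{N'}}$ has two continuous lifts under $g|_{\Omega_{N+1}}$. We shall take $\omega_j$ to be one of them; then $f\circ\omega_j=\Psi_{N'}$.

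By \eqref{eq:route}, there is $x_0\ge4$, independent of $j$, such that $|W(z)|>1$ whenever $A_{N'}(\xi_{N'}(z))\ge x_0$. Choose $\xi^*$ with $A_{N'}(\xi^*)=x_0$; then $\xi^*\ge4$. On $B^*:=\{z\in B_{N'}:\xi_{N'}(z)\ge\xi^*\}$, the map $W$ omits $(-\infty,1]$. By (iv), $W|_{B^*}$ has two lifts $\omega^\pm$, whose values follow $Q_{N+1}^\pm$.

The set $\Gamma_{N'}\cap B^*$ consists of a connected piece of the upper row and a connected, possibly empty, piece of the lower row. Choose $\omega_j$ to agree with $\omega^+$ on the upper piece. We claim that it agrees with $\omega^-$ on the lower piece.

Otherwise the lower piece is nonempty, and $\omega_j=\omega^+$ there too. Consider the rectangle in $B_{N'}$ bounded by the center lines of the lower and upper rows and by the lines $\xi_{N'}=\frac12$ and $\xi_{N'}=\xi^*$. Its interior contains $v_{N'}$, so $W$ maps its boundary to a Jordan curve surrounding $1$. Using $\omega^+$ on the right side and $\omega_j$ on the other three sides, we obtain a closed lift of this curve. This is impossible for a double covering branched over $1$, and the claim follows.

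Now let $z\in\Gamma_{N'}$ and $d:=u_j(\xi_{N'}(z))=|u_j(s_{N'}(z))|+O(1)$. By (iv), \eqref{eq:size} and \eqref{eq:route}, the point $\omega_j(z)$ lies in a cell of level $\alpha_{N+1}+d+O(1)$ in the chain of $Q_{N+1}^+$ or of $Q_{N+1}^-$. In the first case,
\[ \xi_{N+1}(\omega_j(z))=r_{N+1}+d+O(1). \]
In the second case, suppose that $d\le r_{N+1}+O(1)$. Then the cell is in the lower row or a bounded number of steps beyond its left end, so
\[ \xi_{N+1}(\omega_j(z))=r_{N+1}-d+O(1). \]
If $z\notin B^*$, then $d\le x_0$, and either formula gives the result. If $z$ is in the upper piece, then $s_{N'}(z)>0$ and the first formula applies. If $z$ is in the lower piece, then $s_{N'}(z)<0$ and $d\le u_j(r_{N'})=r_{N+1}$, so the second formula applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The map $G_j:=\tau_N\circ\omega_j:\Gamma_{N'}\to\Gamma_N$ is a continuous branch of $f^{-(N'+1)}$. By \eqref{eq:step} and Proposition \ref{prop:straight}, there is $C\ge1$ such that
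\begin{equation}\label{eq:shadow}
|s_N\circ G_j-h_j\circ s_{N'}|\le C\qquad\text{on $\Gamma_{N'}$, for all $j$.}
\end{equation}
Put $n_1:=0$ and $n_{j+1}:=n_j+N_{j+1}+1$, and write $z_j:=f^{n_j}(z)$. Let
\[ K:=\bigcap_{j\ge1}G_1\circ\dots\circ G_{j-1}(\Gamma_{N_j}). \]
For $z\in K$ we have $z_j\in\Gamma_{N_j}$ and $z_j=G_j(z_{j+1})$. By \eqref{eq:shadow}, the limit
\[ \pi_j(z):=\lim_{k\to\infty}h_j\circ\dots\circ h_{k-1}(s_{N_k}(z_k)) \]
exists uniformly on $K$. So $\pi_j:K\to[e_j,\infty)$ is continuous, and
\begin{equation}\label{eq:pi}
\pi_j=h_j\circ\pi_{j+1},\qquad|\pi_j(z)-s_{N_j}(z_j)|\le2C.
\end{equation}
Define $Z:=\{z\in K:\pi_j(z)=e_j\text{ for all }j\}$.

\emph{Claim 1: $Z\ne\emptyset$, and $f^n\to\infty$ uniformly on $Z$.} The sets $Z_j:=\{z\in\Gamma_{N_j}:s_{N_j}(z)\le e_j+2C\}$ are compact and nonempty, and $G_j(Z_{j+1})\subset Z_j$ by \eqref{eq:shadow}. So the sets $G_1\circ\dots\circ G_{j-1}(Z_j)$ have a common point. It belongs to $Z$ by Lemma \ref{lem:param}(a).

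Let $z\in Z$. Then $z_j\in B_N$, $f(z_j)\in B_{N+1}$ and $\xi_{N'}(z_{j+1})=r_{N'}+O(1)$. For $1\le n\le N'$, the point $f^{n+1}(z_j)=\sigma_n\circ\dots\circ\sigma_{N'-1}(z_{j+1})$ lies in $B_n$, and \eqref{eq:route} gives
\begin{equation}\label{eq:end}
\xi_n(f^{n+1}(z_j))=a_n\circ\dots\circ a_{N'-1}(r_{N'})+O(1).
\end{equation}
Since $a_k(\xi)\le\xi$, the main term is at least $A_{N'}(r_{N'})$. This exceeds $\alpha_{N+1}$, because $u_j(r_{N'})>0$. As $\varrho_N$ and $\alpha_{N+1}$ tend to $\infty$ with $j$, the claim follows.

Fix $z^*\in Z$, and let $X$ be the component of $I(f)$ containing $z^*$.

\emph{Claim 2: $X\subset K$.} By (P2), $H_j:=\tau_{N_j}(D)\subset\Gamma_{N_j}$ is a component of $f^{-1}(D)$, and it contains $z^*_j$. Since $I(f)\subset f^{-1}(D)$, the connected set $f^{n_j}(X)$ lies in $H_j$. Again by (P2), $G_1\circ\dots\circ G_{j-1}(H_j)$ is the component of $f^{-n_j}(H_j)$ containing $z^*$. Hence it contains $X$.

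\emph{Claim 3: $X\subset Z$.} Otherwise there are $z\in X$ and $j$ with $\pi_j(z)>e_j$. For $i\ge j$ we have $\pi_i(z)-e_i\ge2^{i-j}(\pi_j(z)-e_j)$. So we can fix $i$ such that $\pi_i(z)>t_i^i>\pi_i(z^*)$. The sets
\[ X^\pm:=\{w\in X:\pm(\pi_k(w)-t^i_k)>0\text{ for some }k\ge i\} \]
are nonempty and open in $X$. They are disjoint: the $h_k$ are nondecreasing, so a strict inequality for one $k$ persists for all larger $k$. Since $X$ is connected, some $w\in X$ belongs to neither set. That is, $\pi_k(w)=t^i_k$ for all $k\ge i$.

For infinitely many $k$ we have $t^i_{k+1}=0$, and thus $\xi_{N_{k+1}}(w_{k+1})\le2C+1$ by \eqref{eq:pi}. By \eqref{eq:route}, the corresponding points $f^{n_k+2}(w)=\Psi_{N_{k+1}}(w_{k+1})$ lie in a fixed bounded part of $B_1$. This contradicts $w\in I(f)$.

\emph{Claim 4: $X$ is a single point.} The sets $f^n(X)$ lie in the closed upper half-plane and, by Claims 1 and 3, tend to $\infty$ uniformly. For large $n$, let $X_n$ be the image of $f^n(X)$ under the branch of the logarithm with imaginary part in $[0,\pi]$. Then $X_n$ is a connected subset of $\mathbb H_{R+8\pi}$ that lies in a single tract of a logarithmic transform $F$ of $f$, and $F(X_n)$ is a vertical translate of $X_{n+1}$. By \eqref{eq:EL},
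\[ \diam X_n\le\tfrac12\diam X_{n+1}. \]
On the other hand, \eqref{eq:end} with $n=1$ shows that $x$, and hence $T(x)$, varies by $O(1)$ on $f^{n_j+2}(X)$. By (P4), $\diam X_{n_j+2}=O(1)$. Therefore $\diam X_n=0$ for all large $n$. As $X$ is connected and $f^n$ has discrete fibers, $X=\{z^*\}$.
\end{proof}

We conclude by observing that such components occur throughout the Julia set $J(f)$.

\begin{cor}[Density of one-point components]
For the function $f$ just constructed, the points $z$ for which $\{z\}$ is a component of $I(f)$ are dense in $J(f)$.
\end{cor}
\begin{proof}
If $f^n(z)=z^*$, then $f^n$ is constant on the component of $I(f)$ containing $z$, so this component is $\{z\}$. We have $z^*\in J(f)$ by \cite[Theorem 1]{EL}. Also $z^*\in\Gamma_1$ is not a singular value, so it has infinitely many preimages. By Montel's theorem, its backward orbit is dense in $J(f)$.
\end{proof}

\end{document}
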